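\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=(\roman*),ref=(\roman*)}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hR}{\widehat{R}}
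\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}

\title[Tight Closure of Two--Generated Ideals]{On Localization of Tight Closure for Two--Generated Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field of prime characteristic, we give a normal three-dimensional hypersurface of multiplicity two in which the ideal $(z,xy^2)$ is tightly closed, but ceases to be so after one element is inverted. The number of generators, the dimension and the multiplicity are all as small as possible. We also show that no two-generated counterexample exists in an $F$-rational threefold, or in a normal $F$-pure Gorenstein threefold, and that both statements fail in dimension four. The proofs measure the $t$-adic growth of Taylor coefficients around a loop of rational curves.
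\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a noetherian domain of characteristic $p>0$, and let $q$ range over the powers of $p$. The \emph{tight closure} $I^*$ of an ideal $I$, due to Hochster and Huneke \cite{HH90}, consists of the $r\in R$ for which some $c\neq0$ satisfies $cr^q\in I^{[q]}$ for all $q$. Here $I^{[q]}$ is generated by the $q$th powers of the elements of $I$.

The localization problem asks whether $(S^{-1}I)^*=S^{-1}(I^*)$ for a multiplicative set $S$. For excellent domains the answer is yes if $I$ is principal or is generated by parameters \cite{AHH93,Smi94}, and also if $\dim R\leq2$ \cite{DT05}. Brenner and Monsky found the first counterexample. A second was given by Borevitz, Nader, Sandstrom, Shapiro, Simpson and Zomback.

\begin{theorem}[\cite{BM10,BNS22}]\label{thm:known}
Let $R=\overline{\FF_2}[t,x,y,z]/(h)$, where
\[ h=tx^2y^2+z^4+xyz^2+x^3z+y^3z\qquad\text{or}\qquad h=tz^4+(x^2+yz)(y^2+xz). \]
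For $I=(x^4,y^4,z^4)$ and $S=\overline{\FF_2}[t]\setminus\{0\}$, the element $y^3z^3$ lies in $(S^{-1}I)^*$ and not in $S^{-1}(I^*)$.
\end{theorem}

Both examples use three generators, multiplicity four and characteristic two, and both invert infinitely many irreducible polynomials. The authors of \cite{BNS22} ask about odd characteristic and about inverting one element, and they propose looking for counterexamples with the mildest possible singularities. Our main result is a counterexample with only \emph{two} generators, in a double point.

\begin{maintheorem*}
Let $k$ be any field of characteristic $p>0$, let
\[ R=\frac{k[t,x,y,z]}{\big((z-x^3)(z-x^2y-ty^3)-xy^6\big)}, \]
and let $I=(z,xy^2)$. Then $R$ is a normal domain and $I^*=I$, but
\[ x^4y\in (IR_t)^*\setminus IR_t. \]
The same holds for the completion $\hR$ of $R$ at $(t,x,y,z)$.
\end{maintheorem*}

By the positive results above, neither the number of generators nor the dimension can be lowered. Nor can the multiplicity, since an excellent local domain of multiplicity one is regular.

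It remains to ask whether a ring with a two-generated counterexample can have good $F$-singularities. This depends on the dimension.

\begin{theorem}\label{thm:mild}\
\begin{enumerate}
\item Let $R$ be a normal domain of dimension three, essentially of finite type over a field of characteristic $p$. Suppose that $R$ is $F$-rational, or is $F$-pure and Gorenstein, or is one of the rings of Theorem \ref{thm:known}. Then the tight closure of every two-generated ideal commutes with every localization.
\item For every $p$, there are $F$-pure normal local domains of dimension four, essentially of finite type over $\overline{\FF_p}$, in which the tight closure of a two-generated ideal does not commute with inverting one element. One such ring is $F$-rational, and another is Gorenstein.
\end{enumerate}
\end{theorem}

No single ring can serve for both examples in (ii), because $F$-rational Gorenstein rings are $F$-regular \cite[\S4]{HH94}. Part (i) also shows that the Main Theorem cannot be reached by choosing a better ideal in the rings of Theorem \ref{thm:known}.

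\subsection{Organization of the article and outline of the proof}

The strategy of \cite{BM10,BNS22} is to find infinitely many fibers $t=\alpha$ on which a tight closure relation fails. In our ring the relation holds wherever $t\neq0$, so the obstruction has to be found near $t=0$.

Section \ref{sec:notation} maps $R$ to a plane containing two rational curves that meet in three points. These points correspond to the roots $\lambda_1,\lambda_2,\lambda_3$ of $\xi^3-\xi^2-t$. In Section \ref{sec:non} we assume that a nonzero $k[[t]]$-multiple of $x^4y$ lies in $(I\hR)^*$, and we extract a sequence of functions along each curve. Each sequence has a finite $t$-adic growth rate $\gamma_j$, which is the same at all three points. Then:
\begin{enumerate}
\item the first two points give $\gamma_1=|\lambda_1|\gamma_2=|\lambda_2|\gamma_2$, with $|\lambda_1|\neq|\lambda_2|$;
\item the third point shows that $\gamma_1$ and $\gamma_2$ are not both zero.
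\end{enumerate}
This is a contradiction. Section \ref{sec:con} proves the containment in $R_t$. These three sections use neither test elements nor Hilbert--Kunz theory. The two parts of Theorem \ref{thm:mild} are proved in Sections \ref{sec:three} and \ref{sec:four}, and Section \ref{sec:questions} has two questions.

Step (i) is a nonarchimedean analogue of an idea from complex geometry. Ueda \cite{Ued91} and Koike \cite{Koi15} showed that monodromy of absolute value different from $1$ around a cycle of rational curves strongly constrains the function theory near the cycle. The translation of tight closure into cohomology classes of syzygy sheaves, used in Sections \ref{sec:three} and \ref{sec:four}, follows Brenner \cite{Bre03}.

\section{Notation and Constructions}\label{sec:notation}

Through Section \ref{sec:con}, let $R$, $\hR$ and $I$ be as in the Main Theorem, and let $g$ be the defining polynomial. Put
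\[ f=x^4y,\qquad J=(z,xy),\qquad \Phi=x^3-x^2y-ty^3,\qquad \varphi(\xi)=\xi^3-\xi^2-t. \]
Since $g\equiv xy(x^4+tx^2y^2-y^5)$ modulo $z$, we have
\begin{equation}\label{eq:quot}
R/I=k[t,x,y]/(xy^2,x^5y),\qquad R/J=k[t,x,y]/(xy).
\end{equation}

\begin{lemma}\label{lem:normal}
The rings $R$ and $\hR$ are normal domains.
\end{lemma}

\begin{proof}
The polynomial $g$ is linear in $t$ with coprime coefficients, so it is irreducible. At a singular point, $\partial_tg=-y^3(z-x^3)$ vanishes. If $y\neq0$, then $z=x^3$, and $g=0$ forces $x=z=0$. But then $\partial_xg=-y^6\neq0$. So $y=0$. Now $g=z(z-x^3)$ and $\partial_zg=z+(z-x^3)$ force $x=z=0$. Thus the hypersurface $R$ is regular in codimension one, and hence normal. By excellence, $\hR$ is normal too.
\end{proof}

\subsection{Leading forms}

We treat the ring $\hR$ with coefficients $\Lambda=k[[t]]$ and the ring $R_t$ with coefficients $\Lambda=k[t^{\pm1}]$ together. Give $x,y,z$ the weights $1,1,3$, and give $\Lambda$ weight zero. Let $\Fil^n$ be the ideal generated by the monomials of weight at least $n$. The associated graded ring is
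\begin{equation}\label{eq:gr}
\frac{\Lambda[x,y,z]}{\big((z-x^3)(z-x^2y-ty^3)\big)}\;\cong\;\{(b_1,b_2)\in\Lambda[x,y]^2 : b_1\equiv b_2 \bmod \Phi\},
\end{equation}
where $z\mapsto(x^3,\,x^2y+ty^3)$. For $b\in\Fil^n$, we write $(b_1,b_2)$ for its class in $\Fil^n/\Fil^{n+1}$. This is a pair of binary forms of degree $n$.

\subsection{Expansions along two curves}

Let $K$ be an algebraic closure of $k((t))$, with its $t$-adic absolute value. The roots of $\varphi$ are transcendental over $\FF_p$, while $\varphi'$ is a nonzero polynomial over $\FF_p$. So $\varphi$ has three distinct nonzero roots in $K$. As $\varphi\equiv\xi^2(\xi-1)$ modulo $t$, we can number them so that
\[ |\lambda_1|=1,\qquad |\lambda_2|<1,\qquad |\lambda_3|<1. \]

In the plane with coordinates $\xi,s$, put $w_1=s-\xi^3$ and $w_2=s-\xi^2-t$. Then $w_2-w_1=\varphi(\xi)$, so the curves $w_1=0$ and $w_2=0$ meet at the three points $P_i=(\lambda_i,\lambda_i^3)$. Let $(\cO_i,\fm_i)$ be the complete local ring of the plane at $P_i$, and let
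\[ \cP_j=K[\xi^{\pm1}][[w_j]]\qquad(j=1,2). \]
For either $j$ we have $\cO_i=K[[\xi-\lambda_i,w_j]]$, so Taylor expansion embeds $\cP_j$ in $\cO_i$.

Now substitute
\[ y=w_1w_2/\xi,\qquad x=\xi y,\qquad z=sy^3. \]
This sends $g$ to $y^6w_1w_2-xy^6=0$. It therefore maps $\hR$ and $R_t$ to $\cP_1$ and $\cP_2$, and the two resulting maps to $\cO_i$ agree. If $b\in\Fil^n$, then $b$ is divisible by $y^n$ in $\cP_j$, the quotient has coefficients in $\Lambda$, and
\begin{equation}\label{eq:lead}
b\equiv(\pm\varphi/\xi)^n\,b_j(\xi,1)\,w_j^n \pmod{w_j^{n+1}}.
\end{equation}
In particular, a nonzero element of $\hR$ is nonzero in some $\cP_j$, and hence in every $\cO_i$.

\begin{definition}
A series in $\cP_j$ has \emph{type $(l,m)$} if each term $\xi^ew_j^n$ occurring in it satisfies
\[ l-n\leq e\leq 3n+m. \]
\end{definition}

Types add under multiplication. The condition becomes weaker when $l$ decreases or $m$ increases.

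\begin{lemma}\label{lem:types}\
\begin{enumerate}
\item If $b\in\Fil^n$, then $b/y^n$ has type $(0,n)$ in $\cP_1$ and in $\cP_2$.
\item If $b\in (z^q,x^qy^q)$, then $b$ has type $(q,0)$ in $\cP_1$ and type $(0,-q)$ in $\cP_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\xi$ has type $(1,1)$, and $y=(w_j^2\pm\varphi w_j)/\xi$ has type $(0,-1)$. The element $s$ has type $(1,3)$ in $\cP_1$ and type $(0,2)$ in $\cP_2$. A monomial $x^\alpha y^\beta z^\delta$ of weight $d\geq n$, divided by $y^n$, equals $\xi^\alpha s^\delta y^{d-n}$. This has type $(0,\alpha+3\delta-d+n)$, and so has type $(0,n)$. That proves (i).

For (ii), note that $xy$ has type $(1,-1)$, while $z$ has type $(1,0)$ in $\cP_1$ and $(0,-1)$ in $\cP_2$. All ring elements have type $(0,0)$ by (i).
\end{proof}

\subsection{The size of a sequence of power series}

In this subsection $K$ may be any field with a nonarchimedean absolute value. Let $(\cO,\fm)$ be a ring of formal power series over $K$ in finitely many variables. The \emph{$n$-jet} of $u\in\cO$ is its class modulo $\fm^n$. Let $|u|_n$ be the largest absolute value of a coefficient of that jet.

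\begin{definition}
The \emph{size} of a sequence $u=(u_q)$ in $\cO$, indexed by the powers of $p$, is
\[ \gamma(u)=\sup_n\ \limsup_{q\to\infty}\ |u_q|_n^{1/q}\in[0,\infty]. \]
\end{definition}

\begin{lemma}\label{lem:size}\
\begin{enumerate}
\item The size depends only on the classes of the $u_q$ modulo $\fm^q$.
\item We have $\gamma(u+u')\leq\max(\gamma(u),\gamma(u'))$. For $\lambda\in K^\times$, the sequence $(\lambda^qu_q)$ has size $|\lambda|\gamma(u)$.
\item For fixed $0\neq c\in\cO$ and $\mu\in K$, the sequence $(\mu^qc)$ has size $|\mu|$.
\item Let $u'$ be a sequence in another such ring. Suppose that for every $n$ there are an $n'$ and a $K$-linear map taking the $n'$-jet of $u_q$ to the $n$-jet of $u'_q$ for all large $q$. Then $\gamma(u')\leq\gamma(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three parts follow from the definition. In (iv), a matrix for the linear map gives $|u'_q|_n\leq C|u_q|_{n'}$ with $C>0$ independent of $q$, and $C^{1/q}\to1$.
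\end{proof}

By (iv), the size does not depend on the choice of coordinates.

\section{The ideal \texorpdfstring{$I$}{I} is tightly closed}\label{sec:non}

We first show that size propagates along each of the two curves.

\begin{lemma}\label{lem:prop}
Fix $j$. For each $q$, let $u_q\in\cP_j$ be congruent modulo $w_j^q$ to a series of type $(0,0)$ whose coefficients have absolute value at most $1$. Then $(u_q)$ has the same size in $\cO_1$, $\cO_2$ and $\cO_3$, and this size is at most $1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:size}(i), we may replace $u_q$ by the series in question. The series of type $(0,0)$, taken modulo $w_j^n$, form a finite-dimensional space $W_n$. The $n$-jet at $P_i$ is a linear function of the class in $W_n$. So $|u_q|_n$ is bounded in $q$, and the size is at most $1$.

Next let $u=\sum r_m(\xi)w_j^m$ have type $(0,0)$ and nonzero class in $W_n$. Choose $m<n$ with $r_m\neq0$. Then $\xi^mr_m$ is a polynomial of degree at most $4m$, so $r_m$ vanishes to order at most $4m$ at $\lambda_i$. In the coordinates $\xi-\lambda_i$ and $w_j$, the series $u$ thus has a term of degree at most $5m$. Its $5n$-jet at $P_i$ is therefore nonzero.

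It follows that the $5n$-jet at $P_i$ of a series of type $(0,0)$ linearly determines its class in $W_n$, and hence its $n$-jets at the other two points. Apply Lemma \ref{lem:size}(iv).
\end{proof}

\begin{theorem}\label{thm:non}
If $0\neq a\in k[[t]]$, then $af\notin(I\hR)^*$.
\end{theorem}

\begin{proof}
Suppose that there is a nonzero $c\in\hR$ such that, for every $q$,
\begin{equation}\label{eq:rel}
Az^q+B(xy^2)^q=c\,a^q(x^4y)^q
\end{equation}
for some $A,B\in\hR$. We omit the dependence of $A$ and $B$ on $q$ from the notation.

\emph{Step 1: $A,B\in\Fil^{2q}$.} Suppose that $A,B\in\Fil^d$ with $d<2q$. The right side of \eqref{eq:rel} lies in $\Fil^{5q}$, so the classes of $A$ and $B$ in degree $d$ satisfy
\[ A_1x^{2q}+B_1y^{2q}=0,\qquad A_2(x^2+ty^2)^q+B_2(xy)^q=0. \]
Each equation is a relation between two coprime forms of degree $2q>d$. So all $A_j$ and $B_j$ vanish, and $A,B\in\Fil^{d+1}$.

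Put $A'=A/y^{2q}$ and $B'=B/y^{2q}$. By Lemma \ref{lem:types}, these have type $(0,2q)$, and $c$ has type $(0,0)$. Dividing \eqref{eq:rel} by $y^{5q}$ gives, in each $\cP_j$,
\begin{equation}\label{eq:rel2}
A's^q+B'\xi^q=c\,a^q\xi^{4q}.
\end{equation}

\emph{Step 2: two series of type $(0,0)$.} Define
\[ U_1=A'-ca^q\xi^q\in\cP_1,\qquad U_2=\xi^{-q}A'-ca^q\xi^q\in\cP_2. \]
Their coefficients lie in $k[[t]]$. We claim that $U_j$ has type $(0,0)$ modulo $w_j^q$.

Modulo $w_1^q$ we have $s^q\equiv\xi^{3q}$, so \eqref{eq:rel2} gives $U_1\equiv-\xi^{-2q}B'$. The left side has type $(0,2q)$ and the right side has type $(-2q,0)$. Together these prove the claim for $U_1$.

Modulo $w_2^q$ we have $s^q\equiv\xi^{2q}+t^q$, so \eqref{eq:rel2} gives
\[ (\xi^{2q}+t^q)\,U_2\equiv-B'-c\,a^qt^q\xi^q. \]
The right side has type $(0,2q)$. Multiplying a nonzero Laurent polynomial by $\xi^{2q}+t^q$ preserves its lowest exponent and raises its highest exponent by $2q$. This proves the claim for $U_2$.

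\emph{Step 3: comparison at the three points.} Put
\[ u_1=U_1+ca^q(\lambda_1\lambda_2)^q,\qquad u_2=U_2+ca^q(\lambda_1+\lambda_2-1)^q. \]
As $q$ varies, $u_j$ satisfies the hypotheses of Lemma \ref{lem:prop}. Let $\gamma_j\leq1$ be its common size at the three points. In each $\cO_i$ the two expansions of $A'$ agree, so
\[ u_1-\xi^qu_2=c\,a^q\big((\xi-\lambda_1)(\xi-\lambda_2)\big)^q. \]
Since $\xi^q\equiv\lambda_i^q$ modulo $\fm_i^q$, we obtain
\[ u_1-\lambda_i^qu_2\equiv c\,\big(a(\lambda_i-\lambda_1)(\lambda_i-\lambda_2)\big)^q \pmod{\fm_i^q}. \]

Now use Lemma \ref{lem:size}. For $i=1,2$ the right side is zero, so $\gamma_1=|\lambda_1|\gamma_2=|\lambda_2|\gamma_2$. Since $\gamma_2$ is finite and $|\lambda_1|\neq|\lambda_2|$, we get $\gamma_1=\gamma_2=0$. For $i=3$ the left side therefore has size zero. But $c\neq0$ in $\cO_3$, so the right side has size $|a(\lambda_3-\lambda_1)(\lambda_3-\lambda_2)|>0$. This is a contradiction.
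\end{proof}

\begin{corollary}\label{cor:closed}
The ideals $I\hR$ and $I$ are tightly closed.
\end{corollary}

\begin{proof}
By \eqref{eq:quot}, the ideal $J\hR$ is radical, so it contains $(I\hR)^*$. Also $J\hR/I\hR\cong k[[t]][x]/(x^4)$, with generator $xy$. Every nonzero submodule of this module contains $ax^3\cdot xy=af$ for some nonzero $a\in k[[t]]$. So Theorem \ref{thm:non} gives $(I\hR)^*=I\hR$. Finally $I^*\subseteq I\hR\cap R$, and this equals $I$ by \eqref{eq:quot}.
\end{proof}

\section{Inverting \texorpdfstring{$t$}{t}, and the containment \texorpdfstring{$f\in(IR_t)^*$}{}}\label{sec:con}

In this section we work in $R_t$, with $\Lambda=k[t^{\pm1}]$. We write $I$ and $J$ for the extended ideals.

\begin{lemma}\label{lem:approx}
If $n\geq5q+2$, then $J^{[q]}\cap\Fil^n\subseteq I^{[q]}+(J^{[q]}\cap\Fil^{n+1})$.
\end{lemma}

\begin{proof}
Let $b\in J^{[q]}\cap\Fil^n$ have class $(b_1,b_2)$. Compare \eqref{eq:lead} with Lemma \ref{lem:types}(ii), recalling that $\varphi$ has degree three and nonzero constant term. We find that $\xi^q$ divides $b_1(\xi,1)$ and that $\deg b_2(\xi,1)\leq n-q$. In other words, $x^q\mid b_1$ and $y^q\mid b_2$.

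The ideal $(x^{2q},y^{2q})$ of $\Lambda[x,y]$ contains all forms of degree at least $4q-1$. So does the ideal $(x^{2q}+t^qy^{2q},\,x^qy^q)$: since $t$ is a unit, it contains $x^{3q}$, $x^qy^q$ and $y^{3q}$. Applying this to $b_1/x^q$ and $b_2/y^q$, we get forms $A_j,B_j$ of degree $n-3q$ with
\[ b_1=A_1x^{3q}+B_1(xy^2)^q,\qquad b_2=A_2(x^2y+ty^3)^q+B_2(xy^2)^q. \]

Divide $A_2-A_1$ by $\Phi$, which is monic of degree three in $x$. The remainder is a form of degree $n-3q\geq2q+2$ with $x$-degree at most two, so it can be written as $uy^{2q}$. Replace $(A_1,B_1)$ by $(A_1+uy^{2q},\,B_1-ux^{2q})$. The expression for $b_1$ remains valid, and now $A_1\equiv A_2$ modulo $\Phi$. Since $b_1\equiv b_2$ and $\Phi$ is coprime to $xy$, we also have $B_1\equiv B_2$.

By \eqref{eq:gr}, these pairs are the classes of elements $A,B\in\Fil^{n-3q}$. Then $b-Az^q-B(xy^2)^q$ lies in $J^{[q]}\cap\Fil^{n+1}$.
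\end{proof}

\begin{theorem}\label{thm:con}
In $R_t$ we have $x^2f^q\in I^{[q]}$ for every $q$.
\end{theorem}

\begin{proof}
The element $x^2f^q$ lies in $J^{[q]}\cap\Fil^{5q+2}$. By Lemma \ref{lem:approx}, it lies in $I^{[q]}+(x,y,z)^n$ for all $n$. Krull's intersection theorem gives $\pi\in(x,y,z)$ with $(1+\pi)x^2f^q\in I^{[q]}$, and hence $(1+\pi^q)x^2f^q\in I^{[q]}$. By \eqref{eq:quot} we have $\pi f\in I$, so $\pi^qf^q\in I^{[q]}$. The result follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Normality is Lemma \ref{lem:normal}, and tight closedness is Corollary \ref{cor:closed}. Theorem \ref{thm:con} puts $f$ in $(IR_t)^*$ and in $(I\hR_t)^*$. By \eqref{eq:quot}, it lies in neither $IR_t$ nor $I\hR_t$.
\end{proof}

Recall that the \emph{plus closure} $I^+\subseteq I^*$ consists of the elements that lie in the expansion of $I$ to some module-finite extension domain. It commutes with localization. Smith proved that $I^*=I^+$ for parameter ideals in excellent domains \cite{Smi94}. That theorem does not extend to two-generated ideals, even in dimension two.

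\begin{corollary}
Take $k=\FF_p$. Tight closure and plus closure differ for the ideal $(z,xy^2)$, both in the finitely generated $\FF_p$-algebra $R_t$ and in the two-dimensional hypersurface $R\otimes_{k[t]}k(t)$.
\end{corollary}

\begin{proof}
In both rings $f$ lies in the tight closure. If it lay in the plus closure, then $af\in I^+\subseteq I^*=I$ in $R$ for some nonzero $a\in k[t]$, contrary to \eqref{eq:quot}.
\end{proof}

\section{Threefolds with no two-generated counterexample}\label{sec:three}

We now prove Theorem \ref{thm:mild}(i). In this section $R$ is a normal domain of dimension three, essentially of finite type over a field of characteristic $p$, and $I=(f_1,f_2)$ with $f_1,f_2\neq0$.

We use the following case of \cite[Theorem 6.1]{HH94}. If $B$ is a domain essentially of finite type over a field and $B_c$ is regular, with $c\neq0$, then some power of $c$ is a test element in $B$ and in all its localizations.

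\begin{lemma}\label{lem:reduce}
Suppose that $(IR_P)^*=I^*R_P$ for all primes $P$ of height two. Then the tight closure of $I$ commutes with every localization.
\end{lemma}

\begin{proof}
The equality also holds at primes of smaller height, where $R$ is regular. Let $\fm$ have height three, and let $u\in R$ lie in $(IR_\fm)^*$. No prime properly contained in $\fm$ contains $I^*:u$. So, after multiplying $u$ by an element outside $\fm$, we may assume that a power of $\fm$ multiplies $u$ into $I^*$. Then $u$ lies in the tight closure of $I$ locally at every maximal ideal. With $c$ a test element as above, $cu^q\in I^{[q]}$ holds locally and therefore globally. So $u\in I^*$, and the equality holds at $\fm$.

Now let $u\in R$ lie in $(S^{-1}I)^*$. If $I^*:u$ missed $S$, it would lie in a prime $P$ missing $S$. Then $u\in(IR_P)^*=I^*R_P$, a contradiction.
\end{proof}

Let $J$ be the reflexive hull of $I$, and write $J^{(n)}$ for its reflexive powers, $n\in\ZZ$. There are exact sequences
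\begin{equation}\label{eq:kos}
0\longrightarrow J^{(-q)}\xrightarrow{(f_2^q,\,-f_1^q)}R^2\longrightarrow I^{[q]}\longrightarrow0.
\end{equation}

\begin{lemma}\label{lem:torsion}
If the class of $JR_P$ is torsion, then $(IR_P)^*=I^*R_P$.
\end{lemma}

\begin{proof}
Write $J^{(n)}R_P=bR_P$. In the normalization of $R_P[b^{1/n}]$, the ideal $I$ expands to $b^{1/n}(g_1,g_2)$, where $(g_1,g_2)$ lies in no prime of height one. Smith's theorem, applied to $(g_1,g_2)$, gives $(IR_P)^*=(IR_P)^+=I^+R_P\subseteq I^*R_P$.
\end{proof}

\subsection{The \texorpdfstring{$F$}{F}-rational case}
Let $P$ have height two. Then $R_P$ is a rational surface singularity \cite{Smi97}, so its class group is finite \cite[Proposition 17.1]{Lip69}. Lemmas \ref{lem:reduce} and \ref{lem:torsion} apply. This use of Lipman's theorem goes back to Williams \cite{Wil95}.

\subsection{The \texorpdfstring{$F$}{F}-pure Gorenstein case}
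Let $(B,\fm)=R_P$ with $P$ of height two, and extend $I$ and $J$ to $B$. By the two lemmas, it suffices to show that $I$ is tightly closed in $B$ when $J$ is not principal.

Suppose that $u\in I^*\setminus I$. Then $u\in J$. Each nonzero $c\in\fm$ has a power $c^{q'}$ that is a test element. Thus $(cu^q)^{q'}\in I^{[qq']}$, and $F$-purity gives $\fm u^q\subseteq I^{[q]}$.

By \eqref{eq:kos}, the module $J^{(q)}/I^{[q]}=H^1_\fm(I^{[q]})$ embeds in $H^2_\fm(J^{(-q)})$. Let $\eta\neq0$ be the image of $u$. Up to sign, it is the \v{C}ech class of $u/(f_1f_2)$ on the punctured spectrum. So the image of $u^q$ is the Frobenius power $\eta^q$, and $\fm\eta^q=0$. Parameters $x_1,x_2$ of $B$ form a regular sequence on $J^{(-q)}$. Hence
\[ \eta^q=\Big[\frac{d_q}{x_1x_2}\Big]\quad\text{for some } d_q\in J^{(-q)}. \]

Since $B$ is Gorenstein, local duality gives $b\in J$ with $b\eta\neq0$ in $H^2_\fm(B)$. By $F$-purity, $b^q\eta^q\neq0$ for all $q$. On the other hand, $J$ is not principal, so the divisorial ideal $bJ^{(-1)}$ lies in a prime $Q$ of height one. Then $b^qd_q\in Q^{(q)}$. As $\widehat B$ is a domain, Chevalley's lemma gives $Q^{(q)}\subseteq(x_1,x_2)$ for large $q$. For such $q$ we get $b^q\eta^q=0$, a contradiction.

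\subsection{The two quartic families}
Let $R$ be a ring of Theorem \ref{thm:known}, let $k=\overline{\FF_2}$, and let $\fp=(x,y,z)$. By the Jacobian criterion, $C=\Proj R\subseteq\PP^2_{k[t]}$ is a regular surface whose generic fiber over $k[t]$ is smooth. So $R$ is regular outside $V(\fp)$, and only $P=\fp$ needs to be checked in Lemma \ref{lem:reduce}.

\begin{lemma}\label{lem:trace}
There are an integer $N$ and a nonzero $\tau\in k[t]$ such that $\tau^{2q}\fp^N\subseteq J^{(q)}J^{(-q)}$ for all $q$.
\end{lemma}

\begin{proof}
The product depends only on the class of $J$, which is represented by $\bigoplus_dH^0(C,\cL(d))$ for a line bundle $\cL$. By Zariski's lemma on the intersection form of a fiber, there are integers $m>0$ and $d$, and a divisor $W$ supported in fibers, such that $\cN=\cL^m(d)\otimes\cO_C(W)$ has degree zero on every component of every fiber. Choose $\tau$ with $\Div(\tau)\pm W\geq0$.

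All powers of $\cN$ are nef over $k[t]$. By the relative form of Fujita's vanishing theorem \cite[Theorem 1.5]{Kee03}, Serre vanishing is uniform under nef twists. Castelnuovo--Mumford regularity then gives an $r>0$ such that $\cN^n\otimes\cL^i(r)$ is globally generated for all $n\in\ZZ$ and $|i|<m$.

Write $q=mn+i$ with $0\leq i<m$. Multiplication by $\tau^n$ takes sections of $\cN^{\pm n}\otimes\cL^{\pm i}(r)$ to sections of $\cL^{\pm q}(r\pm dn)$. So $J^{(q)}J^{(-q)}$ contains $\tau^{2n}\mathfrak c$, where $\mathfrak c$ is generated by forms of degree $2r$ with no common zero on $C$. On each closed fiber, Macaulay's bound shows that $\mathfrak c$ contains all forms of degree $N=3\max(2r,4)$. By Nakayama's lemma, $\fp^N\subseteq\mathfrak c$.
\end{proof}

Let $u\in R$ lie in $(IR_\fp)^*$, and choose $0\neq c\in R$ with $cu^q\in I^{[q]}R_\fp$ for all $q$. We have $u\in IR_Q$ for all primes $Q\subsetneq\fp$. After multiplying $u$ by an element outside $\fp$, we may therefore assume that a power of $\fp$ multiplies $u$ into $I$. The class of $cu^q$ in $R/I^{[q]}$ is then supported on a finite set $Z$ of closed points.

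Since $R$ has depth three along $Z$, the sequence \eqref{eq:kos} gives $H^0_Z(R/I^{[q]})\cong H^2_Z(J^{(-q)})$. Multiplication on $J^{(-q)}$ by an element of $J^{(q)}J^{(-q)}$ factors through a free module, so it kills this cohomology. Lemma \ref{lem:trace} now gives $x^Nc\,(\tau^2u)^q\in I^{[q]}$ for all $q$. Thus $\tau^2u\in I^*$, which completes the proof of Theorem \ref{thm:mild}(i).

\section{\texorpdfstring{$F$}{F}-pure examples in dimension four}\label{sec:four}

To prove Theorem \ref{thm:mild}(ii), we run the argument of Section \ref{sec:non} on the edges of a tetrahedron. In this section $k=\overline{\FF_p}$, $V=k[t]_{(t)}$, and $K=k(t)$ with the $t$-adic absolute value.

\subsection{A blowup of \texorpdfstring{$\PP^3$}{P3}}

Let $x_0,\dots,x_3$ be coordinates on $\PP^3_V$. On each of the six coordinate lines, choose three distinct $k$-points that are not vertices. Replace one of the points on $x_2=x_3=0$ by $(1:t:0:0)$. This gives $18$ disjoint sections over $V$.

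Let $\cX$ be the blowup of these sections, with exceptional divisor $E$. It is smooth over $V$. Write $X$ for its generic fiber and $X_0$ for its special fiber. The strict transforms $D_i$ of the planes $x_i=0$ sum to an anticanonical divisor. Let $\Gamma=\bigcup_v\Gamma_v\subset X$ be the strict transform of the six lines, and let $\Delta\subset\Gamma$ be the triangle in $D_3$. Put $L=\cO_X(3)(-E)$.

\begin{lemma}\label{lem:L}\
\begin{enumerate}
\item The bundle $L$ has a nowhere vanishing section $e_v$ on each $\Gamma_v$. The product of the transition constants around $\Delta$ has absolute value different from $1$. In particular $H^1(\Delta,L)=0$.
\item The bundle $L$ is nef. If $H$ is ample and $j>0$, then $H^0(D_i\cap X,L^q\otimes H^{-j})=0$.
\item Some $\eta\in H^1(X,L)$ has nonzero restriction to $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take for $e_v$ the binary cubic vanishing at the three chosen points. Its values at the two vertices are its extreme coefficients. These can all be taken in $k^\times$, except for one value at $(1:0:0:0)$, which lies in $tk^\times$. So the product has absolute value $|t|^{\pm1}$. It follows that $H^0(\Delta,L)=0$, and $\chi(\Delta,L)=0$ gives the last assertion.

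(ii) The cubics $x_ix_jx_l$ with distinct indices give sections of $L$ having no common zero outside $\Gamma\cup E$. Also $L$ is trivial on each $\Gamma_v$ and ample on $E$. So $L$ is nef. On the surface $D_i\cap X$ we have $L^2=9-9=0$ and $L\cdot H>0$. Hence $(qL-jH)\cdot L<0$ there, and $qL-jH$ is not effective.

(iii) Restrict the sequence $0\to L\to\cO_X(3)\to\cO_{E\cap X}\to0$ to $\Gamma$. We have $H^0(\cO_{E\cap X})=H^0(\cO_{E\cap\Gamma})$ and $H^1(\Gamma,\cO(3))=0$. So $H^1(X,L)\to H^1(\Gamma,L)$ is onto. The target is nonzero because $\chi(\Gamma,L)=6-8<0$.
\end{proof}

\subsection{The rings}

We deform the cone over a union of the $D_i$. Koll\'ar \cite{Kol11} used deformations of cones in this way to construct log canonical singularities. There are two cases:
\[ \text{(G)}\quad\cS=D_0+D_1+D_2+D_3,\qquad\qquad\text{(R)}\quad\cS=D_1+D_2+D_3. \]
In both cases $\Gamma\subset\cS$. Let $\sigma$ be the equation of $\cS$, and let $\cS_0$ be its special fiber.

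The $(p-1)$st power of the anticanonical section with divisor $\sum D_i$ extends the monomial Frobenius splitting of the torus to $X_0$; see \cite[\S1.3]{BK05}. Since $\sigma$ divides that section, the splitting is compatible with $\cS_0$.

The sheaf $\cO_{X_0}(-\cS_0)$ is $\omega_{X_0}$ in case (G) and $\omega_{X_0}(D_0)$ in case (R). The varieties $X_0$ and $D_0\cap X_0$ are blowups of $\PP^3$ and $\PP^2$ at points, so their structure sheaves have no higher cohomology. Serre duality then gives $H^0(\cO_{\cS_0})=k$ and $H^1(\cO_{\cS_0})=0$. In case (R) it also gives $H^2(\cO_{\cS_0})=0$. In case (G), adjunction shows that $\omega_{\cS_0}$ is trivial.

Let $H$ be a sufficiently high power of an ample bundle on $\cX$, and put
\[ \cR=\bigoplus_{n\geq0}H^0(\cX,H^n),\qquad T=\bigoplus_{n\geq0}H^0(\cS,H^n),\qquad M=\bigoplus_{n\geq0}H^0(\cX,H^n(-\cS)). \]
By Serre vanishing and duality, we may assume the following.
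\begin{itemize}
\item The ring $\cR$ is generated in degree one, $H(\cS)$ is very ample, and $T=\cR/\sigma M$.
\item The ring $\overline T=T/tT$ is the section ring of $\cS_0$. It is $F$-split and Cohen--Macaulay.
\item In case (G), $\overline T$ is Gorenstein. In case (R), its top local cohomology lies in negative degrees.
\end{itemize}

Choose $G\in H^0(\cX,H(\cS))$ so that, on both fibers, $\Div G$ is smooth, is transverse to the smooth locus of $\cS$, and misses the four vertices of $\Gamma$. This is possible by Bertini's theorem, since the lifts of a section on $X_0$ are Zariski dense among the sections on $X$. Define
\[ R=\big(\cR/(\sigma-G)M\big)_{(t,\cR_+)},\qquad \fp=\cR_+R. \]
Here $\sigma$ maps $M_n$ to $\cR_n$ and $G$ maps $M_n$ to $\cR_{n+1}$. Multiplication by $\sigma$ is injective, so the ideal of lowest forms of $(\sigma-G)M$ is $\sigma M$. Therefore $\gr_\fp R=T$. It follows that $R$ is Cohen--Macaulay of dimension four, and is Gorenstein in case (G).

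Let $w$ be the tautological section of $H^{-1}$ on the total space $\Spec_\cX\bigoplus_{n\geq0} H^n$. An element $h\in\cR_n$ is the function $hw^n$ on this space. Let $Y$ be the hypersurface $\sigma=Gw$. Since $\sigma$ and $G$ have no common factor, $Y$ is integral, and $Y\to\cX$ is an isomorphism over $G\neq0$. The locus $w=0$ in $Y$ is $\cS$. Its complement $Y^\circ$ is the complement of $V(\cR_+)$ in $\Spec\cR/(\sigma-G)M$.

\begin{lemma}\label{lem:ring}
The ring $R$ is an $F$-pure normal domain. In case (R) it is $F$-rational.
\end{lemma}

\begin{proof}
At a point of $Y^\circ$ with $G=0$, the choice of $G$ makes $d\sigma-w\,dG$ nonzero along the fiber. So $Y^\circ$ is smooth over $V$. Hence the Cohen--Macaulay ring $R$ is regular outside $V(\fp)$, which has codimension three. Thus $R$ is a normal domain, with the same fraction field as $Y$.

The Jacobian of $Y^\circ\to\cX$ is $G$ up to a unit, and $G$ divides $\sigma$ on $Y$. So the anticanonical section of $\cX$ over $k$ with divisor $X_0+\sum D_i$ remains a regular anticanonical section on $Y^\circ$. Its $(p-1)$st power defines the monomial splitting of the field $k(t,x_1/x_0,x_2/x_0,x_3/x_0)$. That splitting therefore preserves $\cO_{Y^\circ}$, and by normality it preserves $R$.

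For case (R) we adapt the degree argument of \cite{FW89}. The ring $(\overline R,\fm)=R/tR$ is a Cohen--Macaulay isolated singularity of dimension three, with associated graded ring $\overline T$. It is a normal domain, and the nonzero elements of some $\fm^N$ are test elements. Let $\fq=(y_1,y_2,y_3)$ lift a linear system of parameters $\bar y_1,\bar y_2,\bar y_3$ of $\overline T$. These form a regular sequence, so the ideal of leading forms of $\fq^{[q]}$ is $(\bar y_1^q,\bar y_2^q,\bar y_3^q)$.

Suppose that $u\in\fq^*\setminus\fq$. Changing $u$ modulo $\fq$, we may assume that its leading form $\bar u$ is not in $(\bar y_1,\bar y_2,\bar y_3)$. The class $[\bar u/(\bar y_1\bar y_2\bar y_3)]\in H^3_{\overline T_+}(\overline T)$ is nonzero, so it has negative degree. Its Frobenius powers are nonzero, and their degrees tend to $-\infty$. But $\fm^Nu^q\subseteq\fq^{[q]}$, so they all lie in the annihilator of $\overline T_+^N$, which has finite length. This is a contradiction.

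So $\fq$ is tightly closed. By \cite[Theorem 4.2]{HH94}, $\overline R$ is $F$-rational, and hence so is $R$.
\end{proof}

\subsection{The ideal}

Fix $m$ so large that $H^1(X,H^m)=0$ and $H^m\otimes L^{\pm1}$ are very ample on $X$. Let $s_1,s_2$ be general sections of $H^m\otimes L^{-1}$. Their common zero scheme, with ideal $\cI$, is a curve that misses $\Gamma$ and meets each $D_i$ in a finite set. Consider the Koszul sequence
\begin{equation}\label{eq:kos2}
0\longrightarrow L\longrightarrow (H^m)^{\oplus2}\xrightarrow{(s_1,s_2)}\cI\otimes H^{2m}\otimes L^{-1}\longrightarrow0.
\end{equation}
The class $\eta$ of Lemma \ref{lem:L}(iii) is the coboundary of a global section $s_0$ of the last sheaf. Choose $0\neq\theta\in H^0(X,H^m\otimes L)$, multiplied by a power of $t$ so that the three sections $f_i=\theta s_i$ lie in $\cR$. Put $I=(f_1,f_2)R$.

The next lemma replaces Lemma \ref{lem:prop}. We regard $\Gamma$ as a curve in $\cS_K\subset Y_K$, and we write $\cI_v$ for the ideal of $\Gamma_v$ in $Y_K$. The variety $Y_K$ is smooth at the four vertices, since $G$ does not vanish there.

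\begin{lemma}\label{lem:prop2}
A sequence $u_q\in H^0(\cO_{Y_K}/\cI_v^q)$ has the same size at the two vertices $P,P'$ of $\Gamma_v$.
\end{lemma}

\begin{proof}
Fix $n$. The space $W=H^0(\cO_{Y_K}/\cI_v^n)$ is finite-dimensional. So the kernels of the maps $W\to\cO_P/(\cI_v^n+\fm_P^{n'})$ stabilize at some $n'$. By Krull's intersection theorem, an element of the stable kernel has zero germ at $P$, and hence at the generic point of $\Gamma_v$. Its germ at $P'$ is then zero too, because $\cI_v^n$ is primary there. So for large $q$ the $n'$-jet of $u_q$ at $P$ linearly determines its $n$-jet at $P'$. Use Lemma \ref{lem:size}(iv) and symmetry.
\end{proof}

Together with Lemma \ref{lem:ring}, the following result proves Theorem \ref{thm:mild}(ii).

\begin{theorem}
We have $f_0\in(IR_t)^*\setminus I^*R_t$.
\end{theorem}

\begin{proof}
Since $L$ is nef, Fujita's vanishing theorem gives an $l>0$ with $H^1(X,L^q\otimes H^l)=0$ for all $q$. Take $0\neq c\in\cR_l$. The Koszul sequence of $s_1^q,s_2^q$, twisted by $H^l$, shows that $cf_0^q\in(f_1^q,f_2^q)\cR_t$. The image $cw^l$ of $c$ in $R$ is nonzero, so $f_0\in(IR_t)^*$.

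Now suppose that $a$ is a power of $t$, that $0\neq c\in R$, and that for each $q$ we have $Af_1^q+Bf_2^q=ca^qf_0^q$ with $A,B\in R$. Cancelling $(\theta w^{2m})^q$ gives, near $\cS_K$ in $Y_K$,
\[ As_1^q+Bs_2^q=c\,a^qs_0^qw^{mq}. \]

\emph{Step 1: $A,B\in\fp^{mq}$.} Suppose that $A,B\in\fp^d$ with $d<mq$. Their classes in $T_d$ are the restrictions of $A/w^d$ and $B/w^d$ to $\cS$. On each component of $\cS_K$ these give a relation between $s_1^q$ and $s_2^q$, and hence a section of $L^q\otimes H^{d-mq}$. This section vanishes by Lemma \ref{lem:L}(ii). So $A,B\in\fp^{d+1}$.

Thus $A'=A/w^{mq}$ and $B'=B/w^{mq}$ are sections of $H^{mq}$ near $\cS_K$, and $A's_1^q+B's_2^q=ca^qs_0^q$.

\emph{Step 2: a sequence along each line.} Near $\Gamma$, the sequence \eqref{eq:kos2} is an exact sequence of vector bundles. We use it to view $L$ inside $(H^m)^{\oplus2}$. Since $H^1(\Gamma_v,L)=0$, we can lift $s_0$ to a section $\beta_v$ of $(H^m)^{\oplus2}$ on $\Gamma_v$. At a common vertex $P$ of $\Gamma_v$ and $\Gamma_{v'}$, write
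\[ e_{v'}(P)=\lambda\,e_v(P),\qquad\beta_{v'}(P)-\beta_v(P)=\mu\,e_v(P). \]
Since $H^1(\Delta,L)=0$, we can choose the lifts on $\Delta$ to agree at its three vertices. Each remaining line contains just one vertex of $\Delta$, and we add a multiple of $e_v$ to its lift so that it agrees there too. Thus $\mu=0$ except at the fourth vertex. Some $\mu$ at the fourth vertex is nonzero, since otherwise the lifts would glue and $\eta|_\Gamma$ would vanish.

The coordinatewise powers $\beta_v^q$ and $e_v^q$ are well defined modulo $\cI_v^q$. So there is a unique $u_v\in H^0(\cO_{Y_K}/\cI_v^q)$ with
\begin{equation}\label{eq:uv}
(A',B')-c\,a^q\beta_v^q=u_ve_v^q.
\end{equation}
At a common vertex we obtain
\begin{equation}\label{eq:glue}
u_v-\lambda^qu_{v'}\equiv(\mu a)^qc\pmod{\fm_P^q}.
\end{equation}

\emph{Step 3: the sizes are finite.} Fix a vertex $P$ of $\Gamma_v$. Order a $V$-basis $h_0,\dots,h_r$ of $\cR_1$ so that $h_0(P)\neq0$ and all values $(h_i/h_0)(P)$ lie in $V$. Each $h_i/h_0$ then lies in $V+\fm_P$. So, for fixed $n$, the $n$-jets of all monomials in the $h_i/h_0$ are uniformly bounded.

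Modulo $\fp^{mq+n}$, the element $A$ is a $V$-linear combination of monomials in the $h_iw$ of degrees $mq,\dots,mq+n-1$. So the $n$-jet of $A'/h_0^{mq}$ is a $V$-linear combination of jets of monomials in the $h_i/h_0$ multiplied by $(h_0w)^j$, with $0\leq j<n$. It is therefore bounded independently of $q$. The same holds for $B'/h_0^{mq}$. In the trivialization by $h_0$, we have $\beta_v^q\equiv\beta_v(P)^q$ and $e_v^q\equiv e_v(P)^q$ modulo $\fm_P^q$. Reading \eqref{eq:uv} in a coordinate where $e_v(P)\neq0$ shows that $u_v$ has finite size $\gamma_v$ at $P$. By Lemma \ref{lem:prop2}, it has the same size at the other vertex of $\Gamma_v$.

\emph{Step 4: going around the triangle.} Wherever $\mu=0$, the congruence \eqref{eq:glue} gives $\gamma_v=|\lambda|\gamma_{v'}$. By Lemma \ref{lem:L}(i), this forces $\gamma_v=0$ for the lines of $\Delta$, and then for the other three lines. At the fourth vertex, \eqref{eq:glue} now gives $|\mu a|=0$ for every $\mu$. This contradicts Step 2.
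\end{proof}

\section{Questions}\label{sec:questions}

\subsection{\texorpdfstring{$F$}{F}-pure hypersurfaces}
The rings of Section \ref{sec:four} have large embedding dimension. Is there a two-generated counterexample in a normal $F$-pure hypersurface? By Theorem \ref{thm:mild}(i), one of finite type over a field would have dimension at least four.

\subsection{The role of loops}
Both of our constructions depend on loops in a configuration of curves. Suppose that a normal threefold has, at each point of codimension two, a resolution whose geometric exceptional fiber is a tree of smooth curves. Does the tight closure of every two-generated ideal commute with localization?

\end{document}
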